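\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ve}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}
\title[Soliton resolution on the half-line]{SOLITON RESOLUTION FOR KDV ON THE HALF-LINE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution for the KdV equation on the right half-line. For every initial datum in $L^2(\R^+)$ and every boundary datum in $H^\sigma(\R^+)$, $\sigma>\frac13$, the solution converges in $L^2(\R^+)$ to a finite or infinite sum of solitons with distinct speeds. No smallness, spatial weight or spectral condition is assumed. For compatible $H^1$ data the convergence holds in $H^1(\R^+)$. Under the zero boundary condition, the number of solitons equals the number of negative Dirichlet eigenvalues of the initial Lax operator. We also extend the stability theorem of Cavalcante and Mu\~noz to $L^2$ perturbations and to nonzero boundary data. The proof rests on a family of monotone quantities built from the Weyl function.
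\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting of the problem}
We consider real-valued solutions of the following initial boundary value problem (IBVP) for the Korteweg-de Vries (KdV) equation, where $\R^+:=(0,\infty)$:
\be\label{IBVP}
\begin{cases}
\partial_tu+\partial_x(\partial_x^2u+u^2)=0,& (x,t)\in\R^+\times\R^+,\\
u(x,0)=u_0(x),& x\in\R^+,\\
u(0,t)=f(t),& t\in\R^+.
\end{cases}
\ee
It describes long waves in a channel with a wave maker at one end. On the whole line, KdV has the solitons $Q_c(x-ct-x_0)$, where
\[
Q_c(x)=\frac{3c}2\sech^2\Big(\frac{\sqrt c\,x}2\Big),\qquad c>0.
\]
They do not solve \eqref{IBVP} unless $f$ happens to be their trace. However, solitons move to the right, while linear waves move to the left, where the boundary absorbs them. One therefore expects that only solitons survive as $t\to+\infty$. This is the soliton resolution conjecture for \eqref{IBVP}, which is mentioned in \cite{CM1}.

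\subsection{Previous results on the half-line}
The well-posedness of \eqref{IBVP} was studied by Bona and Winther \cite{BW}, Bona, Sun and Zhang \cite{BSZ}, Colliander and Kenig \cite{CK} and Holmer \cite{Holmer}, among others. The local theory has recently reached $H^{-3/4}$ \cite{Cav}. Faminskii \cite{Fa} proved global well-posedness for $u_0\in L^2$ and $f\in H^\sigma$, $\sigma>\frac13$.

The closest work to ours is due to Cavalcante and Mu\~noz. In \cite{CM1} they assume that $f\equiv0$, $u_0(0)=0$ and $\|u_0-Q_c(\cdot-L)\|_{H^1(\R^+)}<\alpha$, with $\alpha$ small and $L$ large. They prove that $u(t)$ stays within $C(\alpha+e^{-\sqrt cL})$ of a translate of $Q_c$ in $H^1(\R^+)$. In \cite{CM2} they prove asymptotic stability in the same setting, following Martel and Merle \cite{MM}. That result leaves out the intermediate region between the boundary and the soliton, where small solitons may live.

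A different approach is the Riemann-Hilbert method of Fokas \cite{Fo}, see also Fokas and Lenells \cite{FL}. It describes the emergence of solitons under smoothness and decay assumptions on the data and on the unknown boundary values.

On the whole line, solitons and multi-solitons are stable in $L^2$ \cite{MV,AMV} and in $H^{-1}$ \cite{BK,KV}. Resolution into solitons and radiation is known for rapidly decaying data, see \cite{GT} and the references therein. For the Benjamin-Ono equation, see \cite{GGM}.

\subsection{Main results}
Our first result allows data of any size, and describes the solution on the entire half-line.

\begin{thm}[Soliton resolution]\label{T1}
Let $u_0\in L^2(\R^+)$ and $f\in H^\sigma(\R^+)$ with $\sigma>\frac13$, and let $u$ be the solution of \eqref{IBVP} given by Theorem \ref{well}. There exist $J\in\{0,1,2,\dots\}\cup\{\infty\}$, $J$ speeds $c_1>c_2>\dots>0$, $C^1$ functions $x_j$ with $x_j'(t)\to c_j$, and a nondecreasing integer-valued function $N(t)\to J$, such that
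\be\label{res}
\lim_{t\to+\infty}\Big\|u(t)-\sum_{j\le N(t)}Q_{c_j}(\cdot-x_j(t))\Big\|_{L^2(\R^+)}=0.
\ee
Moreover, the following holds.
\begin{enumerate}
\item We have $\|u(t)\|_{L^2(\R^+)}^2\to6\sum_jc_j^{3/2}<\infty$, and $-c_j/4$ is the limit of the $j$-th Dirichlet eigenvalue of $-\partial_x^2-\frac13u(t)$.
\item If $u_0,f\in H^1(\R^+)$ and $u_0(0)=f(0)$, then \eqref{res} holds in $H^1(\R^+)$.
\item If $f\equiv0$, then $J$ is the number of negative Dirichlet eigenvalues of $-\partial_x^2-\frac13u_0$. In particular, $\|u(t)\|_{L^2(\R^+)}\to0$ if and only if this operator is nonnegative.
\end{enumerate}
\end{thm}

Near a soliton we also have a bound for all times.

\begin{thm}[Stability]\label{T2}
Let $c>0$ and $\sigma>\frac13$. There exist $\alpha_0,C_0>0$ such that, whenever
\be\label{alpha}
\alpha:=\|u_0-Q_c(\cdot-L)\|_{L^2(\R^+)}+\|f\|_{H^\sigma(\R^+)}+e^{-\sqrt cL}\le\alpha_0,
\ee
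there is a $C^1$ function $\rho$ with
\be\label{stab}
\|u(t)-Q_c(\cdot-\rho(t))\|_{L^2(\R^+)}+|\rho'(t)-c|\le C_0\alpha\qquad\text{for all }t\ge0.
\ee
In this case \eqref{res} holds with $J\geq1$, $|c_1-c|\le C_0\alpha$ and $\sum_{j\ge2}c_j^{3/2}\le C_0\alpha^2$. If $u_0(0)=f(0)$, the same is true with all the norms in \eqref{res}, \eqref{alpha} and \eqref{stab} replaced by $H^1(\R^+)$ norms.
\end{thm}

The main theorem of \cite{CM1} is the case $f\equiv0$ of the last assertion. Stability under small nonzero boundary data was conjectured there.

\begin{rem}[On the distance to the boundary]
Take $f\equiv0$ and $u_0=Q_c(\cdot-L)$. By \eqref{Wsol} below, the operator in (3) has one negative eigenvalue if $L>0$, and none if $L\le0$. Hence exactly one soliton emerges for every $L>0$, and the solution tends to zero for $L\le0$.
\end{rem}

\begin{rem}[On the number of solitons]
Let $f\equiv0$, $u_0\in H^1(\R^+)$ and $u_0(0)=0$. If there is exactly one negative eigenvalue, then $u$ converges in $H^1(\R^+)$ to one soliton, up to translations. The existence of such a solution was left open in \cite{CM1}. The case $J=\infty$ also occurs, for example for $u_0=x/(1+x^2)$.
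\end{rem}

\begin{rem}[On the hypotheses]
Some decay of $f$ is necessary. Indeed, $-6(x+L)^{-2}$ is a stationary solution, whose constant boundary value is as small as we like. The regularity in Theorem \ref{T1} is that of the global $L^2$ theory in \cite{Fa}. For the $H^1$ statements we need $f\in H^1$, and we do not reach the class $H^{2/3}$ allowed by \cite{Fa}. We give no rate in \eqref{res}, and we do not claim that $x_j(t)-c_jt$ converges.
\end{rem}

\subsection{Comments on the proof}
A sum rule distributes the mass over the spectrum of the Lax operator. The main new ingredient is the identity \eqref{dN}. When $f\equiv0$, it gives a decreasing quantity for each nonreal spectral parameter with positive real part. These quantities force all the mass not carried by eigenvalues to leave the half-line. The solution is then a sum of squared eigenfunctions, and an interaction estimate shows that they separate and become solitons.

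Several tools are classical. The function $r$ below is the Miura-Gardner transform \cite{MGK}, used for stability in \cite{MV,AMV,BK}. Lemma \ref{sumrule} is a variant of the trace formula of \cite{ZF} and of the sum rules of Killip and Simon \cite{KS}. Lemma \ref{deficit} uses the usual duality for Lieb-Thirring inequalities, see \cite{FGL}; a variational description of multi-solitons by their eigenvalues is given in \cite{KV}. The evolution of Weyl functions in a quarter plane is studied in \cite{Sa}, and \eqref{dlam} is a Dubrovin equation. Subsection \ref{ss:H1} uses Kato's smoothing identity \cite{Kato} as in \cite{MM}. Section \ref{S6} uses the zero extension of \cite{CM1}, the commutation argument of \cite{BL} and Weinstein's functional \cite{We}.

\subsection{Organization of this paper}
Section \ref{S2} contains the Cauchy theory and the spectral estimates. Global bounds are obtained in Section \ref{S3}. Theorem \ref{T1} is proved in Sections \ref{S4} and \ref{S5}, and Theorem \ref{T2} in Section \ref{S6}. Two computations are postponed to the appendices.

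\section{Preliminaries}\label{S2}

\subsection{Notation and function spaces}
We write $\|\cdot\|$ for the norm of $L^2(\R^+)$. A dot denotes a time derivative, and $\int$ denotes an integral in $x$ over $\R^+$ unless otherwise indicated. We work with
\[
q:=-\tfrac13u,\qquad p:=-\tfrac13f,\qquad \Theta:=q_{xx}-3q^2,
\]
so that $q_t=-\Theta_x$ and $q(0,t)=p(t)$. We put $q_0:=q(\cdot,0)$, $p_1:=q_x(0,\cdot)$ and $\Theta_0:=\Theta(0,\cdot)$. The soliton becomes
\[
S_\kappa:=-\tfrac13Q_{4\kappa^2}=-2\kappa^2\sech^2(\kappa\,\cdot),\qquad S_\kappa''=3S_\kappa^2+4\kappa^2S_\kappa,\qquad\int_\R S_\kappa^2=\tfrac{16}3\kappa^3.
\]

We may assume that $\frac13<\sigma<\frac12$. Then $C_c^\infty(\R^+)$ is dense in $H^\sigma(\R^+)$, and characteristic functions of intervals are uniformly bounded multipliers on $H^\sigma(\R)$. We extend $p$ by zero. Thus $p\in H^\sigma(\R)\subset L^2\cap L^6$, and $\|p\mathbf 1_{(T,\infty)}\|_{H^\sigma}\to0$ as $T\to\infty$.

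\subsection{Existence and continuity}

\begin{thm}[Faminskii, \cite{Fa}]\label{well}
Let $T>0$ and let $s\ge0$ be an integer. Let $u_0\in H^s(\R^+)$ and $f\in H^{\frac{s+1}3+\epsilon}(0,T)$, with $\epsilon>0$ if $s=0$ and $\epsilon=0$ otherwise. Assume the compatibility conditions at $x=t=0$; there is none for $s=0$, and only $u_0(0)=f(0)$ for $s=1$. Then \eqref{IBVP} has a solution with
\[
\partial_t^ju\in C([0,T];H^{s-3j}(\R^+)),\qquad \partial_x^lu\in C([0,\infty);H^{\frac{s-l+1}3}(0,T)),
\]
for $0\le3j\le s$ and $0\le l\le s+1$. The map from the data to the solution is Lipschitz on balls in these norms.
\end{thm}

We call a solution \emph{smooth} if it belongs to $C^1([0,T];H^s(\R^+))$ for all $s$. We approximate the data by smooth compactly supported functions, equal to a common constant near the corner. Such data are compatible to all orders. Hence our solution is a limit of smooth solutions, with convergence of $q$ in $C([0,T];L^2)$, of $p$ in $H^\sigma$ and of $p_1$ in $L^2(0,T)$. In the setting of Theorem \ref{T1}(2), we also have convergence of $q$ in $C([0,T];H^1)$, of $p$ in $H^1$ and of $\Theta_0$ in $L^2(0,T)$. An identity whose terms are continuous for these topologies therefore extends, in integrated form, to all solutions.

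\subsection{The Weyl function}
For real $q\in L^2(\R^+)$, let $H_q=-\partial_x^2+q$ with the Dirichlet condition. We refer to \cite{Te} for the standard facts that follow. The essential spectrum is $[0,\infty)$. The negative eigenvalues $\lambda_j=-\kappa_j^2$ are simple and are listed in increasing order. We set $\lambda_j=0$ if there are fewer than $j$ of them, so that $\lambda_j$ is continuous in $q$. Let $\psi_j$ be the real normalized eigenfunctions, and put $g_j:=\psi_j^2$ and $\gamma_j:=\psi_j'(0)^2$.

For $z\notin[0,\infty)$ we write
\[
z=E+i\eta=k^2,\qquad k=a+ib,\qquad b>0.
\]
Let $\psi(x,z)$ be a nonzero $L^2$ solution of $-\psi''+q\psi=z\psi$; it is unique up to a factor. Define
\[
m:=\psi'/\psi,\qquad r:=m-ik,\qquad y:=\im m,
\]
so that
\be\label{ric}
r'+2ikr+r^2=q.
\ee
If $\eta>0$, then $\psi$ has no zeros, $y>0$, and
\be\label{herg}
y(0,z)=\int_\R\frac{\eta\,d\nu(\lambda)}{(\lambda-E)^2+\eta^2},
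\ee
where $\nu$ is the spectral measure of $H_q$ and $\nu(\{\lambda_j\})=\gamma_j$. For $q=S_\kappa(\cdot-L)$ and $z=-K^2$,
\be\label{Wsol}
\psi=e^{-Kx}\big(K+\kappa\tanh\kappa(x-L)\big).
\ee

There is $\ve_0>0$ such that, if $\|q\|\le\ve_0b^{3/2}$, the equation
\be\label{fix}
r(x)=-\int_x^\infty e^{2ik(s-x)}\big(q-r^2\big)(s)\,ds
\ee
is solved by contraction in $L^2\cap L^\infty$, with
\be\label{rbound}
b\|r\|+b^{1/2}\|r\|_{L^\infty}\lesssim\|q\|,\qquad |r|\le b/2.
\ee
The solution is holomorphic in $z$, and Lipschitz in $q$ for the norm in \eqref{rbound}. It is the function $r$ defined above, because $\exp\int_0^x(ik+r)$ decays. For general $q$ we apply this on $(X,\infty)$ with $X$ large, and solve the linear equation on $[0,X]$. We find that $r\in H^1(\R^+)$ whenever $\psi$ has no zeros, with continuous dependence on $(q,z)$. In that case we define
\[
\Gamma(z):=\int r(x,z)^2dx.
\]
For $\eta>0$ we also define
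\[
\fe:=\frac{(y-a)^2}{y},\qquad \cN(z):=2b\int\fe(x,z)\,dx,\qquad\varphi(s):=s-1-\log s\ge0.
\]
Note that $a\varphi(y/a)\le\fe$ and $y\le 2a+\min\{\fe,2a\varphi(y/a)\}$.

\begin{lem}[Sum rule]\label{sumrule}
For $\eta>0$,
\be\label{ImG}
\im\Gamma(z)=\cN(z)+a\,\varphi\big(y(0,z)/a\big).
\ee
Moreover, there is a positive measure $\mu=\mu_q$ on $\R$ such that
\be\label{mu}
4\Gamma(z)=\int_\R\frac{d\mu(\lambda)}{\lambda-z},\qquad\mu(\R)=\|q\|^2,
\ee
and on $(-\infty,0)$ we have
\be\label{muneg}
d\mu=\sum_{\lambda_j<0}\Big(8|\lambda|^{1/2}\mathbf 1_{(\lambda_j,0)}\,d\lambda+4\gamma_j\delta_{\lambda_j}\Big).
\ee
\end{lem}
\begin{proof}
See Appendix \ref{A}.
\end{proof}

In particular we obtain the Lieb-Thirring inequality in the form
\be\label{LT}
\tfrac{16}3\sum_j\kappa_j^3+4\sum_j\gamma_j\le\|q\|^2.
\ee

\begin{lem}\label{deficit}
If $H_q$ has at least $N$ negative eigenvalues, then
\[
\Big\|q+4\sum_{j\le N}\kappa_jg_j\Big\|^2\le D_N(q):=\|q\|^2-\tfrac{16}3\sum_{j\le N}\kappa_j^3.
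\]
\end{lem}
\begin{proof}
Let $V=-4\sum_{j\le N}\kappa_jg_j$. Then $\langle\psi_j,H_V\psi_j\rangle=-\kappa_j^2+\langle V-q,g_j\rangle$. We use \eqref{LT} for $V$, then Jensen's inequality, and then the tangent line to $s\mapsto s_-^{3/2}$ at $-\kappa_j^2$:
\[
\|V\|^2\ge\tfrac{16}3\operatorname{tr}(H_V)_-^{3/2}\ge\tfrac{16}3\sum_{j\le N}\langle\psi_j,H_V\psi_j\rangle_-^{3/2}\ge\tfrac{16}3\sum_{j\le N}\kappa_j^3+2\langle V-q,V\rangle.
\]
This is the claim after rearranging.
\end{proof}

\begin{lem}\label{vanish}
There is $c_*>0$, depending only on an upper bound for $\|q\|$, such that for $x,E\ge0$ and $0<\eta\le1$,
\be\label{ybounds}
\int_0^\infty a\,\varphi\big(y(x,z)/a\big)\,dE\le\frac\pi4\|q\|^2,\qquad y(x,z)\ge c_*\eta.
\ee
Moreover, for each fixed $q\in L^2(\R^+)$,
\be\label{Nvanish}
\lim_{\eta\to0}\int_\eta^\infty\cN(E+i\eta)\,dE=0.
\ee
\end{lem}
\begin{proof}
By \eqref{mu}, $\int_\R\im\Gamma\,dE=\frac\pi4\|q\|^2$. Applying this and \eqref{ImG} to $q(\cdot+x)$ gives the first bound. At $z=E+i$ we have $a\ge2^{-1/2}$ and $a\varphi(y/a)\le\frac14\|q\|^2$, so $y\ge c_*$. The second bound follows, since $y/\eta$ is decreasing in $\eta$ by \eqref{herg}.

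Now let $E\ge\eta$, so that $b=\eta/(2a)\le\sqrt\eta/2$, and let $0<\ve<1$. If $y\ge\ve a$, then $2b\fe\le C_\ve\sqrt\eta\,a\varphi(y/a)$. If $y<\ve a$, then
\[
2b\fe\le\frac{a\eta}y\le\frac a{c_*}\le\frac{a\varphi(y/a)}{c_*\varphi(\ve)}.
\]
We use these bounds for $x<X$. For $x>X$ we apply \eqref{ImG} to $q(\cdot+X)$. The result is
\[
\int_\eta^\infty\cN\,dE\le\frac\pi4X\Big(C_\ve\sqrt\eta+\frac1{c_*\varphi(\ve)}\Big)\|q\|^2+\frac\pi4\|q\|_{L^2(X,\infty)}^2.
\]
Let $\eta\to0$, then $\ve\to0$, and finally $X\to\infty$.
\end{proof}

\section{Mass and Energy estimates}\label{S3}

From now on the objects above are those of $q(t)$, and we write $\mu_t:=\mu_{q(t)}$. Unless an argument $x$ is shown, $m,r,y,\fe$ are evaluated at $x=0$. We set
\[
\cE(q):=\int(q_x^2+2q^3),\qquad\Xi:=2pm+4zr-p_1,\qquad\omega:=p-2ikr.
\]

\subsection{Evolution of the spectral quantities}

\begin{lem}\label{evol}
Let $q$ be a smooth solution. Then
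\be\label{dME}
\frac d{dt}\|q\|^2=-p_1^2+2p\Theta_0+2p^3,\qquad\frac d{dt}\cE(q)=-\Theta_0^2-2p_1\dot p.
\ee
If $z$ is not an eigenvalue, then
\be\label{dr}
\dot r=2p_1m-\Theta_0-3p^2+(2p+4z)(p-2ikr-r^2).
\ee
If $\psi(\cdot,z)$ has no zeros, then
\begin{gather}
\dot\Gamma=-2r\Xi-\omega^2+2pr^2,\qquad \dot r=\dot\Gamma-\Theta_0-2ik\Xi,\label{dG}\\
\frac d{dt}\big(\|q\|^2+4z\Gamma\big)=-\Xi^2-2p\dot r.\label{dPhi}
\end{gather}
If $\eta>0$ and $r=\xi+i\zeta$ with $\xi,\zeta$ real, then
\be\label{dN}
\dot\cN=-\frac{8b}y(a\xi+b\zeta)^2-16bE\,\fe-4bp\Big(y-\frac{a^2}y\Big).
\ee
Finally, while $\lambda_j<0$,
\begin{gather}
\dot\lambda_j=(2p+4\lambda_j)\gamma_j,\label{dlam}\\
\partial_tg_j=\partial_x\big(2g_j''-6qg_j+12\lambda_jg_j\big)+2\psi_j\chi_j,\label{dg}
\end{gather}
where $\chi_j\in H^2(\R^+)$ is determined by
\be\label{chi}
(-\partial_x^2+q-\lambda_j)\chi_j=\dot\lambda_j\psi_j,\quad\chi_j(0)=-(2p+4\lambda_j)\psi_j'(0),\quad\int\chi_j\psi_j=2\gamma_j.
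\ee
\end{lem}
\begin{proof}
See Appendix \ref{B}.
\end{proof}

\subsection{The work done by the boundary}
A subscript $K>0$ means that $z=-K^2$. For $K$ large we put
\be\label{Phi}
\Phi_K(q):=\|q\|^2-4K^2\Gamma_K=\int_\R\frac\lambda{\lambda+K^2}\,d\mu_q(\lambda).
\ee
This quantity measures the mass at frequencies above $K$. Let $\delta:=3\sigma-1>0$, and let $\|\cdot\|_2$ be the norm of $L^2(0,T)$.

\begin{lem}\label{work}
Let $q$ be a smooth solution on $[0,T]$, and let $P:=\|p\|_{H^\sigma(\R)}$. Assume that $K_0\ge\max\{1,P^2\}$ and that $\|q(t)\|\le\ve_0K_0^{3/2}$ on $[0,T]$. Then
\[
\cA:=P+\|p_1\|_2+\sup_{K\ge K_0}\Big(\|\Xi_K\|_2+K^{1/2}\|r_K\|_{L^\infty(0,T)}\Big)
\]
is finite. For $t\le T$ and $K\ge K_0$ we have, with constants depending only on $\sigma$,
\begin{align}
\Big|\|q(t)\|^2-\|q_0\|^2+\int_0^tp_1^2\Big|&\lesssim K_0P\cA,\label{w1}\\
\Big|\Phi_K(q(t))-\Phi_K(q_0)+\int_0^t\Xi_K^2\Big|&\lesssim K^{-\delta}P\cA.\label{w2}
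\end{align}
\end{lem}
\begin{proof}
By \eqref{rbound},
\be\label{trivial}
|\Phi_K(q)|+K|r_K|^2\lesssim\|q\|^2.
\ee
Integrating \eqref{dPhi} in time, and integrating its last term by parts, we see that $\cA<\infty$.

We have $|r_K|\le\min\{K,\cA K^{-1/2}\}$ and $P\le K^{1/2}$. The definitions give $2K\omega_K=2pr_K-p_1-\Xi_K$, and therefore $\|\omega_K\|_2\lesssim\cA/K$. Since $\omega_K^2=2Kr_K(\omega_K+p)+p^2$ and $\|p^2\|_2\lesssim P^2$, the identities \eqref{dG} give first $\|\dot\Gamma_K\|_2\lesssim K\cA$ and then
\be\label{rdot}
\|\dot r_K+\Theta_0\|_2\lesssim K\cA.
\ee

Fix $K\ge K_0$ and write $p=\sum_N\pi_N$, where $N=K,2K,4K,\dots$. Here $\pi_K$ contains the time frequencies $|\tau|\le K^3$ of $p$, and for $N>K$, $\pi_N$ contains those with $(N/2)^3<|\tau|\le N^3$. For all $N\ge K$,
\[
\|\dot\pi_N\|_{L^2}\lesssim PN^{2-\delta},\qquad\|\pi_N\|_{L^\infty}\lesssim PN^{\frac12-\delta},\qquad\|\dot\pi_N\|_{H^{-\sigma}}\lesssim PN^{1-2\delta}.
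\]
For $N>K$ we also have $\|\pi_N\|_{L^2}\lesssim PN^{-1-\delta}$. Using $r_N=(\omega_N-p)/(2N)$ and $\|p\mathbf 1_{(0,t)}\|_{H^\sigma}\lesssim P$, we get
\[
\Big|\int_0^t\pi_N\dot r_N\Big|=\Big|\big[\pi_Nr_N\big]_0^t-\frac1{2N}\int_0^t\dot\pi_N(\omega_N-p)\Big|\lesssim N^{-\delta}P\cA.
\]
For $N>K$, \eqref{rdot} gives $|\int_0^t\pi_N(\dot r_K-\dot r_N)|\lesssim N^{-\delta}P\cA$. Summing over $N$,
\[
\Big|\int_0^tp\,\dot r_K\Big|\lesssim K^{-\delta}P\cA.
\]
Together with \eqref{dPhi}, this proves \eqref{w2}. Taking $K=K_0$ and using \eqref{rdot} again, we get $|\int_0^tp\,\Theta_0|\lesssim K_0P\cA$. Since $\int_\R|p|^3\lesssim P^3\le K_0P\cA$, \eqref{w1} follows from \eqref{dME}.
\end{proof}

\begin{prop}\label{global}
Let $u_0,f$ be as in Theorem \ref{T1}.
\begin{enumerate}
\item The quantity $\sup_t\|q(t)\|+\|p_1\|_{L^2(\R^+)}$ is bounded in terms of $\|q_0\|+\|p\|_{H^\sigma}$, and $\|q(t)\|$ has a limit as $t\to\infty$.
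\item We have $\lim_{\Lambda\to\infty}\sup_{t\ge0}\mu_t([\Lambda,\infty))=0$.
\item In the setting of Theorem \ref{T1}(2), $q(t)$ is bounded in $H^1$, $\Theta_0\in L^2(\R^+)$, and $\cE(q(t))$ has a limit.
\end{enumerate}
\end{prop}
\begin{proof}
Consider first a smooth solution as in Lemma \ref{work}, and let $R=\sup_{[0,T]}\|q\|$. By \eqref{w1}, \eqref{w2} and \eqref{trivial}, we have $\cA^2+R^2\lesssim P^2+\|q_0\|^2+K_0P\cA$. Hence
\[
\cA+R\le C(\|q_0\|+K_0P).
\]
Choose $K_0$ so large that $\|q_0\|$ and this right-hand side are at most $\frac12\ve_0K_0^{3/2}$. By continuity, the hypothesis of the lemma then holds for every $T$, and the bound is uniform along the approximating sequence. This proves the bounds in (1). Next we apply \eqref{w1} starting from a time $T_0$, and pass to the limit:
\[
\big|\|q(t)\|^2-\|q(T_0)\|^2\big|\le\int_{T_0}^\infty p_1^2+C\|p\mathbf 1_{(T_0,\infty)}\|_{H^\sigma},\qquad t\ge T_0.
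\]
So $\|q(t)\|$ converges.

By \eqref{LT}, $\mu_t$ is supported in a fixed half-line $[-C,\infty)$. Thus \eqref{Phi} and \eqref{w2} give
\[
\tfrac12\mu_t([K^2,\infty))\le\Phi_K(q(t))+CK^{-2}\le\Phi_K(q_0)+CK^{-\delta}.
\]
Since $\Phi_K(q_0)\to0$ by dominated convergence, (2) follows.

Finally, in (3) we have $p_1\dot p\in L^1(\R^+)$, and $\cE(q)\ge\frac12\|q_x\|^2-C$ by the Gagliardo-Nirenberg inequality. The claims follow from \eqref{dME}.
\end{proof}

\section{Start of proof of Theorem \ref{T1}: the radiation leaves the half-line}\label{S4}

In this section and the next, constants may depend on the solution. The identities \eqref{dN} and \eqref{dlam} hold for it by approximation.

\begin{lem}\label{eig}
Each $\kappa_j(t)$ has a limit $\beta_j\ge0$. If $\beta_j>0$, then $\gamma_j$ is integrable near $t=\infty$.
\end{lem}
\begin{proof}
Suppose that $\lambda_j(t)\not\to0$. Then there are $\ve>0$ and arbitrarily large $t_1$ with $\lambda_j(t_1)<-\ve$. By \eqref{LT}, $\gamma_j$ is bounded. So, as long as $\lambda_j<-\ve/2$,
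\[
\dot\lambda_j\le-2\ve\gamma_j+2|p|\gamma_j\le-\ve\gamma_j+C\ve^{-1}p^2.
\]
Choose $t_1$ with $C\ve^{-1}\int_{t_1}^\infty p^2<\ve/2$. Then the inequality holds for all $t\ge t_1$. Since $\lambda_j$ is bounded below, it converges and $\gamma_j$ is integrable.
\end{proof}

Let $J$ be the number of positive $\beta_j$, and put $c_j:=4\beta_j^2$. The next result is the core of the proof.

\begin{prop}\label{core}
We have $\displaystyle\lim_{t\to\infty}\|q(t)\|^2=\tfrac{16}3\sum_j\beta_j^3$.
\end{prop}
\begin{proof}
The inequality $\ge$ follows from \eqref{LT}. To prove the converse, fix $\Lambda\ge2$. For dyadic $\eta\in(0,1]$ define
\[
Y_\eta(t):=\int_\eta^\Lambda\cN(E+i\eta)\,dE,\qquad W_\eta(t):=\int_\eta^\Lambda\fe(0,E+i\eta)\,dE.
\]
We claim that
\be\label{claim}
W_\eta\in L^1(\R^+),\qquad\lim_{\eta\to0}\limsup_{t\to\infty}Y_\eta(t)=0.
\ee
If $p\equiv0$, this follows at once from \eqref{dN} and \eqref{Nvanish}. Steps 1 and 2 deal with general $p$.

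\medskip
\emph{Step 1. A differential inequality.} For $E\ge\eta$ we have $\sqrt E\le a\le2\sqrt E$, so $b\le\sqrt\eta/2$ and $8bE\ge2\eta^{3/2}$. Also,
\[
|y-a^2/y|=\sqrt{\fe(\fe+4a)}\le\fe+2\sqrt{a\fe}.
\]
If $|p|\le E$, the last term of \eqref{dN} is therefore at most $8bE\fe+2\eta p^2/E$. If $|p|>E$, it is at most $|p|(4by+2a\eta/y)\le|p|(2\sqrt\eta\,y+Ca)$, by \eqref{ybounds}. Integrating in $E$,
\be\label{dY}
\dot Y_\eta+2\eta^{3/2}W_\eta\le2\eta\log\frac\Lambda\eta\,p^2+C|p|^{5/2}+2\sqrt\eta\,|p|\mathbf 1_{|p|>\eta}\int_0^{|p|}y(0,E+i\eta)\,dE.
\ee

Let $n\ge1$ be a parameter. At a time when $|p|>\eta$, let $h$ be the dyadic number with $n|p|\le h<2n|p|$. Suppose that $h\le1$. Comparing the Poisson kernels in \eqref{herg}, and then using $y\le2a+\fe$, we get
\[
\int_0^{|p|}y(0,E+i\eta)\,dE\lesssim\int_\R\frac{h^2\,d\nu(\lambda)}{h^2+\lambda^2}\lesssim\int_h^{2h}y(0,E+ih)\,dE\lesssim h^{3/2}+W_h.
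\]
If $h>1$, then $y\le2a+2a\varphi(y/a)$ and \eqref{ybounds} bound the same integral by $C(|p|^{3/2}+1)\lesssim h^{3/2}$. Hence the last term of \eqref{dY} is at most
\[
C\sqrt\eta\,n^{3/2}|p|^{5/2}+\sum_{\eta<h\le1}\theta_{\eta/h}\,h^{3/2}W_h,\qquad\theta_s:=\frac{C\sqrt s}n,
\]
where the sum is over dyadic $h$. We fix $n$ so large that $\sum_{l\ge1}\theta_{2^{-l}}\le1$.

\medskip
\emph{Step 2. Proof of \eqref{claim}.} Fix $T\ge0$ and let $X_\eta:=\eta^{3/2}\int_T^\infty W_\eta\,dt$. By Step 1,
\[
\max\Big\{\sup_{t\ge T}Y_\eta(t),\,2X_\eta\Big\}\le A_\eta+\sum_{\eta<h\le1}\theta_{\eta/h}X_h,
\]
where
\[
A_\eta:=Y_\eta(T)+\int_T^\infty\Big(2\eta\log\frac\Lambda\eta\,p^2+C(1+\sqrt\eta\,n^{3/2})|p|^{5/2}\Big)dt.
\]
By \eqref{Nvanish}, $A_\eta$ converges to $\bar A:=C\int_T^\infty|p|^{5/2}$ as $\eta\to0$. By induction on $\eta=1,\frac12,\frac14,\dots$, we have $X_\eta\le\sup_hA_h<\infty$. This proves the first part of \eqref{claim}.

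Now $\bar X:=\limsup_{\eta\to0}X_\eta$ is finite and satisfies $2\bar X\le\bar A+\bar X$. Therefore
\[
\limsup_{\eta\to0}\,\sup_{t\ge T}Y_\eta(t)\le\bar A+\bar X\le2\bar A.
\]
Letting $T\to\infty$ gives the second part.

\medskip
\emph{Step 3. Conclusion.} By \eqref{mu} and \eqref{ImG},
\[
\mu_t([-\eta,\Lambda/2])\lesssim\int_\eta^\Lambda\im\Gamma(E+i\eta)\,dE\le Y_\eta(t)+W_\eta(t),
\]
with an absolute constant. By \eqref{LT}, the number of eigenvalues below $-\eta$ is bounded uniformly in $t$. For large $t$ their indices therefore lie in a fixed finite set $I$, on which $\beta_j>0$. By \eqref{muneg},
\[
\mu_t((-\infty,-\eta))\le\sum_{j\in I}\big(\tfrac{16}3\kappa_j(t)^3+4\gamma_j(t)\big).
\]
By \eqref{claim} and Lemma \ref{eig}, $W_\eta+\sum_{j\in I}\gamma_j$ tends to zero along a sequence of times going to infinity. Since $\mu_t(\R)=\|q(t)\|^2$ converges, we obtain
\[
\lim_{t\to\infty}\|q(t)\|^2\le\tfrac{16}3\sum_j\beta_j^3+C\limsup_{t\to\infty}Y_\eta(t)+\sup_t\mu_t([\Lambda/2,\infty)).
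\]
Let $\eta\to0$ and then $\Lambda\to\infty$, using Proposition \ref{global}(2).
\end{proof}

Below, $N$ is an integer with $0\le N\le J$, and $\ve_N^2:=\frac{16}3\sum_{j>N}\beta_j^3$. The notation $N\to J$ means $N=J$ if $J$ is finite. We have shown that $D_N(q(t))\to\ve_N^2$, so Lemma \ref{deficit} gives
\be\label{squares}
\limsup_{t\to\infty}\Big\|q(t)+4\sum_{j\le N}\kappa_j(t)g_j(t)\Big\|\le\ve_N.
\ee
By \eqref{LT}, $4\gamma_j\le D_N$ for every $N$, so $\gamma_j(t)\to0$. Thus the Cauchy data of $\psi_j(t)$ at $x=0$ tend to zero, and $\psi_j(t)\to0$ locally uniformly. From \eqref{squares} we deduce that
\be\label{local}
\|q(t)\|_{L^2(0,R)}\to0\qquad\text{for every }R>0.
\ee

\section{End of proof of Theorem \ref{T1}}\label{S5}

\subsection{The speeds are distinct}
Suppose that $\beta_j=\beta_{j+1}=\beta>0$. Let $z=-\kappa^2$ with $\beta/2\le\kappa\le2\beta$, and put $\ell:=\int e^{-2\kappa x}q$. For smooth solutions,
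\[
\dot\ell=\Theta_0+2\kappa p_1+4\kappa^2p-8\kappa^3\ell+6\kappa\int e^{-2\kappa x}q^2.
\]
We add this to \eqref{dr}. While $z$ is not an eigenvalue, $v:=r+\ell$ satisfies
\[
\dot v+8\kappa^3v=2p_1r+(4\kappa^2-2p)r^2+4\kappa pr-p^2+6\kappa\int e^{-2\kappa x}q^2.
\]
The trace $\Theta_0$ has cancelled, so this identity extends to our solution.

While $|r|\le1$, the right-hand side is $O(r^2+p^2+p_1^2+\int e^{-\beta x}q^2)$. We now use Duhamel's formula from a time $T$, together with \eqref{local} and $p,p_1\in L^2(\R^+)$:
\[
|r(t)|\le|r(T)|+C\sup_{[T,t]}r^2+o(1).
\]
Here $o(1)\to0$ as $T\to\infty$, uniformly in $t$ and $\kappa$. Fix $\ve$ small and then $T$ large. If $|r(T)|<\ve$, then $|r(t)|\le3\ve$ for as long as $z$ is not an eigenvalue. But $|r|$ blows up when an eigenvalue reaches $z$. Hence $z$ is not an eigenvalue for any $t\ge T$.

At time $T$, $r$ takes all real values as $z$ runs through $(\lambda_j(T),\lambda_{j+1}(T))$. So $|r(T)|<\ve$ on a nonempty open subinterval. This subinterval separates $\lambda_j(t)$ from $\lambda_{j+1}(t)$ for all $t\ge T$, which is a contradiction. Therefore $c_1>c_2>\cdots$.

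\subsection{Modulation}
Fix $j$ with $\beta_j>0$, and take $t$ large. Constants may now depend on $j$. The eigenvalue $\lambda_j(t)$ stays at a fixed positive distance from the rest of the spectrum, and $\psi_j$ is bounded in $H^2$. Define
\[
x_j(t):=\int xg_j\,dx.
\]
The function $(x-x_j)\psi_j$ is orthogonal to $\psi_j$, and $(H_q-\lambda_j)\big[(x-x_j)\psi_j\big]=-2\psi_j'$. The spectral gap gives
\be\label{var}
\|(x-x_j)\psi_j\|\lesssim1.
\ee
Since $\psi_j\to0$ locally, we have $x_j\to\infty$. Moreover, $\sqrt{\gamma_j}\lesssim\|\psi_j\|_{L^2(0,1)}\lesssim1/x_j$. Using the gap in \eqref{chi} for the function $\chi_j-\chi_j(0)e^{-x}$, we also get $\|\chi_j\|\lesssim(1+|p|)\sqrt{\gamma_j}$.

Multiply \eqref{dg} by $x$ and integrate. Since $g_j(0)=g_j'(0)=0$, we obtain
\be\label{dx}
\begin{aligned}
\dot x_j&=V_j+2\int(x-x_j)\psi_j\chi_j+4\gamma_jx_j=V_j+O\big((1+|p|)\sqrt{\gamma_j}\big),\\
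V_j&:=12\kappa_j^2+6\int qg_j.
\end{aligned}
\ee
Next, for $i\ne j$ with $\beta_i>0$, consider the interaction functional
\[
I_{ij}(t):=\iint_{0<x<x'}g_i(x)g_j(x')\,dx\,dx'\in[0,1].
\]
When we differentiate it using \eqref{dg}, the terms containing $q$ and $g''$ cancel. As $g_i''(0)=2\gamma_i$, what remains is
\be\label{mor}
\dot I_{ij}=12(\lambda_i-\lambda_j)\int g_ig_j+O\big((1+|p|)(\sqrt{\gamma_i}+\sqrt{\gamma_j})\big).
\ee
The constants are uniform along the smooth approximations on compact time intervals. By \eqref{var}, $x_j$ is continuous in $q$. Hence \eqref{dx} and \eqref{mor} hold for our solution.

\begin{lem}\label{profile}
Let $t_n\to\infty$ be such that $\int g_ig_j(t_n)\to0$ for all $i\ne j$ with $\beta_i>0$. Then, along $t_n$,
\[
\|4\kappa_jg_j+S_{\beta_j}(\cdot-x_j)\|\to0,\qquad V_j\to c_j.
\]
\end{lem}
\begin{proof}
Extend $\psi_j$ by zero. By \eqref{var} and the $H^1$ bound, a subsequence of $\psi_j(\cdot+x_j)$ converges in $L^2\cap L^\infty(\R)$ to some $\Psi\in H^1(\R)$, with $\int_\R\Psi^2=1$ and $\int_\R x\Psi^2=0$. We have $\|g_i\psi_j\|^2\le\|g_i\|_{L^\infty}\int g_ig_j\to0$. So \eqref{squares}, with $N\to J$, gives
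\[
\|(q+4\kappa_jg_j)\psi_j\|\to0.
\]
Hence $\Psi''=\beta_j^2\Psi-4\beta_j\Psi^3$ on $\R$. The only nonzero centered $H^1$ solutions are $\pm\sqrt{\beta_j/2}\,\sech(\beta_jx)$, so $-4\beta_j\Psi^2=S_{\beta_j}$. Finally,
\[
\int qg_j\to-4\beta_j\int_\R\Psi^4=-\tfrac43\beta_j^2.
\]
Therefore $V_j\to12\beta_j^2-8\beta_j^2=c_j$.
\end{proof}

Since $\beta_i\ne\beta_j$, \eqref{mor} shows that the time averages of $\int g_ig_j$ tend to zero. By Lemma \ref{profile} and a contradiction argument, for each $\ve>0$ there are $N$ and $\ve'>0$ with the following property: $|V_j(t)-c_j|\le\ve$ whenever $t$ is large and $\sum_{i\le N,\,i\ne j}\int g_ig_j\le\ve'$. The remaining times have density zero, and $V_j$ is bounded. So \eqref{dx} gives $x_j(t)/t\to c_j$.

It follows that $|x_i-x_j|\to\infty$ for $i\neq j$, and then \eqref{var} implies that $\int g_ig_j\to0$ as $t\to\infty$. Thus Lemma \ref{profile} applies to every sequence $t_n\to\infty$, and \eqref{squares} becomes
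\be\label{L2res}
\limsup_{t\to\infty}\|q(t)-S^N(t)\|\le\ve_N,\qquad S^N(t):=\sum_{j\le N}S_{\beta_j}(\cdot-x_j(t)).
\ee
By \eqref{dx}, we also have $x_j(t+s)-x_j(t)\to c_js$ uniformly for $s\in[0,1]$. We replace $x_j(t)$ by $\int_0^1x_j(t+s)\,ds-c_j/2$, and extend it to a $C^1$ function on $[0,\infty)$. This changes $x_j$ by $o(1)$, and now $x_j'\to c_j$. Letting $N(t)$ increase slowly enough to $J$, we obtain \eqref{res} and (1).

\subsection{The zero boundary condition}
Let $p\equiv0$. While $\kappa_j>0$, \eqref{dlam} and \eqref{LT} give
\[
0\le\frac d{dt}\log\kappa_j=2\gamma_j\le C.
\]
If $\kappa_j(0)>0$, the lower bound gives $\beta_j>0$. If $\kappa_j(0)=0$, the upper bound and continuity give $\kappa_j\equiv0$. This proves (3).

\subsection{Convergence in the energy space}\label{ss:H1}
Assume now the hypotheses of (2). Let $T\ge1$ and $R>c_1$, with $c_1:=0$ if $J=0$. Put
\[
\phi(x):=\big(1+e^{R-x/T}\big)^{-1}.
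\]
Then $0<\phi'\le\phi/T$, $|\phi''|\le\phi'$ and $\phi\le e^{x/T-R}$. For smooth solutions we have $\partial_t(q_x^2+2q^3)=\partial_x(2q_xq_t+\Theta^2)$, and hence
\begin{align*}
\frac d{dt}\int\phi\,(q_x^2+2q^3)={}&-\phi(0)(\Theta_0^2+2p_1\dot p)-2\phi'(0)p_1\Theta_0\\
&-\int\phi'(3\Theta^2+6q^2\Theta)-2\int\phi''q_x\Theta\\
\le{}&-\int\phi'\Theta^2+\frac CT\int\phi\,(q_x^2+q^2)+Ce^{-R}(\Theta_0^2+p_1^2+\dot p^2).
\end{align*}
Here we used the $L^\infty$ bound from Proposition \ref{global}(3). The integrated inequality passes to our solution by lower semicontinuity.

Below, $o(1)$ refers to $T\to\infty$ with $R$ fixed. By \eqref{L2res} and $x_j(t)/t\to c_j$,
\[
\int\phi\,(q_0')^2+\sup_{t\le T}\int\phi\,q^2\le Ce^{-R}+o(1).
\]
Gronwall's lemma now gives
\[
\sup_{t\le T}\int\phi\,q_x^2+\int_0^T\!\!\int\phi'\Theta^2\le Ce^{-R}+o(1).
\]
On $[0,RT]$ we have $\phi'\ge e^{-R}/(4T)$. So there is $t_T\in[T/2,T]$ such that
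\[
\|q(t_T)\|_{H^2(0,RT)}\le C_R,\qquad\|q_x(t_T)\|_{L^2(RT,\infty)}^2\le Ce^{-R}+o(1).
\]
The solitons separate and $\sum\beta_j^3<\infty$. Hence $\limsup_{t\to\infty}\|S^N(t)\|_{H^2}$ is bounded independently of $N$. Also, $S^N(t_T)\to0$ in $H^1(RT,\infty)$. Interpolating with \eqref{L2res} on $(0,RT)$, we obtain
\be\label{seq}
\limsup_{T\to\infty}\|q(t_T)-S^N(t_T)\|_{H^1}^2\le C_R\,\ve_N+Ce^{-R}.
\ee

By \eqref{L2res} and the $L^\infty$ bound, $\int q^3(t)$ has a limit. So does $\cE(q(t))$, and therefore so does $\|q_x(t)\|^2$. Letting $N\to J$ and then $R\to\infty$ in \eqref{seq}, we see that this last limit is $\sum_j\|S_{\beta_j}'\|_{L^2(\R)}^2$. An integration by parts, with $S^N_x(0,t)\to0$, gives
\[
\limsup_{t\to\infty}|\langle q_x-S^N_x,S^N_x\rangle|\le C\ve_N.
\]
Consequently,
\[
\limsup_{t\to\infty}\|q_x(t)-S^N_x(t)\|^2\le\sum_{j>N}\|S_{\beta_j}'\|_{L^2(\R)}^2+C\ve_N.
\]
The right-hand side tends to zero as $N\to J$. Choosing $N(t)$ to grow slowly enough proves (2). The proof of Theorem \ref{T1} is complete.

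\section{Proof of Theorem \ref{T2}}\label{S6}

Let $\kappa:=\sqrt c/2$. Constants now depend only on $c$ and $\sigma$.

\subsection{Extension to the whole line}
Let $\hat q$ be the extension of $q$ by zero, and let $-\hat\kappa^2$ be the bottom of the spectrum of $-\partial_x^2+\hat q$ on $\R$. Define
\[
\hat D:=\|q\|^2-\tfrac{16}3\hat\kappa^3,\qquad s_K(\hat\kappa):=-16\int_0^{\hat\kappa}\frac{\tau^4\,d\tau}{K^2-\tau^2}.
\]

\begin{lem}\label{static}
There are $\delta_0,K_1>0$ such that the following holds.
\begin{enumerate}
\item If $h:=\hat q-S_\kappa(\cdot-L)$ satisfies $\|h\|_{L^2(\R)}\le\delta_0$, then
\[
0\le\hat D\le\|h\|_{L^2(\R)}^2,\qquad|\hat\kappa-\kappa|\lesssim\|h\|_{L^2(\R)}.
\]
\item If $|\hat\kappa-\kappa|+\hat D\le\delta_0$, there is $x_0\in\R$ such that, for all $K\ge K_1$,
\begin{gather}
\|\hat q-S_{\hat\kappa}(\cdot-x_0)\|_{L^2(\R)}+K^{1/2}|r_K(0)|\lesssim\hat D^{1/2},\label{s1}\\
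-C\hat D^{5/3}\le\Phi_K(q)-s_K(\hat\kappa)\le C\hat D.\label{s2}
\end{gather}
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $\hat\kappa>0$, and let $w$ be the logarithmic derivative of the ground state on $\R$. Then $w=\hat\kappa$ on $(-\infty,0]$, and $w+\hat\kappa\in H^1(\R^+)$. Put $\tilde q:=w^2-\hat\kappa^2-w'$, so that $\hat q=\tilde q+2w'$. As in \cite{BL},
\[
\int_\R(\hat q^2-\tilde q^2)=4\int_\R w'(w^2-\hat\kappa^2)=\tfrac{16}3\hat\kappa^3.
\]
Hence $\hat D=\|\tilde q\|_{L^2(\R)}^2\ge0$.

To prove (1), write $S_\kappa(\cdot-L)=-4\kappa\Psi^2$, where $\Psi$ is its normalized ground state. Using $\Psi$ as a test function gives $\hat\kappa^2\ge\kappa^2-\langle h,\Psi^2\rangle>0$. By convexity,
\[
\tfrac{16}3\hat\kappa^3\ge\tfrac{16}3\kappa^3-8\kappa\langle h,\Psi^2\rangle=\|q\|^2-\|h\|_{L^2(\R)}^2.
\]
This bounds $\hat D$. The bound on $\hat\kappa$ follows from $\frac{16}3\hat\kappa^3=\|q\|^2-\hat D$.

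To prove (2), let $x_0$ be a zero of $w$. Put $w_0:=-\hat\kappa\tanh\hat\kappa(x-x_0)$ and $v:=w-w_0$. Then $v'=2w_0v+v^2-\tilde q$, that is,
\[
v(x)=\int_{x_0}^x\frac{\cosh^2\hat\kappa(s-x_0)}{\cosh^2\hat\kappa(x-x_0)}\,(v^2-\tilde q)(s)\,ds.
\]
The kernel is at most $4e^{-2\hat\kappa|x-s|}$. A continuity argument on the intervals $[x_0-X,x_0+X]$ gives $\|v\|_{H^1(\R)}\lesssim\hat D^{1/2}$. Since $\hat q-S_{\hat\kappa}(\cdot-x_0)=\tilde q+2v'$, this bounds the first term in \eqref{s1}. Restricting to $x<0$, we get $e^{-2\hat\kappa x_0}\lesssim\hat D^{1/2}$. By \eqref{Wsol}, the value of $r_K(0)$ for the potential $S_{\hat\kappa}(\cdot-x_0)$ is $O(e^{-2\hat\kappa x_0}/K)$. The Lipschitz dependence in \eqref{rbound} completes the proof of \eqref{s1}.

Now let $q^X:=\hat q(\cdot-X)\in L^2(\R^+)$, with $X\to\infty$. We have $\kappa_1(q^X)\to\hat\kappa$ by the min-max principle, so $D_1(q^X)\to\hat D$. We also have $\gamma_1(q^X)\to0$, because the eigenfunction is a hyperbolic sine on $(0,X)$. Remove from $\mu_{q^X}$ the term $j=1$ of \eqref{muneg}. The remaining measure has mass at most $D_1(q^X)$, and by \eqref{LT} it is supported in $[-CD_1(q^X)^{2/3},\infty)$. So \eqref{Phi} gives
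\[
-C\hat D^{5/3}-o(1)\le\Phi_K(q^X)-s_K(\hat\kappa)\le\hat D+o(1).
\]
Finally, continue $r_K(x)$ to $x<0$ by \eqref{ric} with potential $\hat q$. There $|r_K(x)|\le|r_K(0)|e^{Kx}$, so
\[
0\le\Phi_K(q)-\Phi_K(q^X)=4K^2\int_{-X}^0r_K^2\lesssim K|r_K(0)|^2\lesssim\hat D.
\]
This proves \eqref{s2}.
\end{proof}

\subsection{Almost conserved quantities}
Assume \eqref{alpha}, and suppose first that $q$ is smooth. By Proposition \ref{global}, we can fix $K_0\ge K_1$ such that Lemma \ref{work} applies on every $[0,T]$. By Lemma \ref{static}(1), $\hat D(0)\lesssim\alpha^2$ and $|\hat\kappa(0)-\kappa|\lesssim\alpha$. Define
\[
\Delta:=\alpha^2+\sup_{t\le T}\big(\hat D(t)+|\hat\kappa(t)-\hat\kappa(0)|\big),
\]
and assume that $\Delta\le\delta_1$, where $\delta_1<\delta_0/2$ is a small constant.

By Lemma \ref{static}(2), uniformly for $t\le T$ and $K\ge K_0$,
\[
\big|\|q(t)\|^2-\|q_0\|^2\big|+|\Phi_K(q(t))-\Phi_K(q_0)|+K|r_K|^2\lesssim\Delta.
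\]
So \eqref{w1} and \eqref{w2} give $\cA^2\lesssim\Delta+\alpha\cA$, and hence $\cA\lesssim\Delta^{1/2}$. Using them once more, we see that $\|q(t)\|^2$ and $\Phi_{K_0}(q(t))$ exceed their initial values by at most $C\alpha\Delta^{1/2}$. In view of \eqref{s2}, this implies
\begin{align*}
\tfrac{16}3\big(\hat\kappa(t)^3-\hat\kappa(0)^3\big)+\hat D(t)&\le C\alpha\Delta^{1/2},\\
s_{K_0}(\hat\kappa(t))-s_{K_0}(\hat\kappa(0))&\le C\alpha\Delta^{1/2}+C\Delta^{5/3}.
\end{align*}
Since $s_{K_0}'(\kappa)<0$, the second line bounds $\hat\kappa(0)-\hat\kappa(t)$ from above. The first line then bounds $\hat\kappa(t)-\hat\kappa(0)$ and $\hat D(t)$. We obtain $\Delta\lesssim\alpha\Delta^{1/2}+\Delta^{5/3}$, and so $\Delta\lesssim\alpha^2$ if $\delta_1$ is small.

For $\alpha_0$ small, continuity shows that this bound holds for every $T$. It extends to all solutions by approximation. By \eqref{s1},
\be\label{close}
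\|\hat q(t)-S_\kappa(\cdot-x_0(t))\|_{L^2(\R)}\lesssim\alpha\qquad\text{for all }t\ge0.
\ee

\subsection{End of the proof}
Fix an odd function $Z\in C_c^\infty(-1,1)$ with $\int_\R S_\kappa'Z\ne0$. The implicit function theorem gives $\rho(t)=x_0(t)+O(\alpha)$, locally unique, such that $\int_\R\hat q\,Z(x-\rho)=0$. Then \eqref{close} holds with $\rho$ in place of $x_0$. Restricting it to $x<0$ gives $e^{-2\kappa\rho}\lesssim\alpha$, and in particular $\rho>1$. By the weak form of the equation, $\rho$ is $C^1$ and
\[
\rho'\int qZ'(x-\rho)=\int\big(qZ'''(x-\rho)-3q^2Z'(x-\rho)\big).
\]
Since $S_\kappa''-3S_\kappa^2=cS_\kappa$, we get $\rho'=c+O(\alpha)$. This proves \eqref{stab}.

The solitons in \eqref{res} separate from each other. Comparing with \eqref{stab}, we see that one of them has speed $c+O(\alpha)$, and that the others have total mass $O(\alpha^2)$. This gives the bounds on the $c_j$.

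Finally, suppose that \eqref{alpha} holds with $H^1$ norms and that $u_0(0)=f(0)$. Let $\mathcal W(q):=\cE(q)+c\|q\|^2$. By \eqref{dME} and Young's inequality, $\frac d{dt}\mathcal W(q)\le C(p^2+\dot p^2)$. Therefore
\be\label{Wein}
\mathcal W(q(t))\le\mathcal W(q_0)+C\alpha^2.
\ee
Write $q=S+h$ on $\R^+$, with $S=S_\kappa(\cdot-\rho)$. Then
\[
\mathcal W(q)=\mathcal W(S)-2S'(0)h(0)+\int\big(h_x^2+(c+6S)h^2+2h^3\big).
\]
Here $\|h\|+|S'(0)|\lesssim\alpha$, and $\mathcal W(S)$ differs by $O(\alpha^2)$ from its value on the whole line, which does not depend on $\rho$. We use the same expansion at $t=0$, with $L$ in place of $\rho$. Then \eqref{Wein} gives $\|h_x\|^2\lesssim\alpha^2+\alpha\|h\|_{H^1}$. Hence $\|h\|_{H^1}\lesssim\alpha$. Together with Theorem \ref{T1}(2), this completes the proof.

\appendix

\section{Proof of Lemma \ref{sumrule}}\label{A}

Let $\eta>0$, and write $r(x)=\xi+i\zeta$, so that $\zeta=y-a$. The imaginary part of \eqref{ric} reads $2\xi=-y'/y+2b\zeta/y$. Therefore
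\[
\im r^2=2\xi\zeta=2b\fe-(y-a\log y)'.
\]
Since $y\to a$ at infinity, integration gives \eqref{ImG}.

Thus $\Gamma$ is holomorphic in the upper half-plane, with $\im\Gamma\ge0$. By \eqref{fix} and \eqref{rbound}, $2ikr\to q$ in $L^2$ as $z=i\eta\to i\infty$. Hence $-4z\Gamma(z)\to\|q\|^2$, and \eqref{mu} follows from the Herglotz representation theorem.

To prove \eqref{muneg}, fix $b_0>0$ and choose $X$ such that $\|q\|_{L^2(X,\infty)}\le\ve_0b_0^{3/2}$. Normalize $\psi$ by $\psi(X,z)=1$. Then $\psi(0,z)$ is holomorphic in the region $\{b>b_0\}$. It is real on $(-\infty,-b_0^2)$ and positive for very negative $z$. Its zeros are simple and are exactly the eigenvalues in this region. Integrating \eqref{ric} over $(0,X)$, we find that for $\eta>0$,
\[
\Gamma(z)=m(0,z)+2ik\log\psi(0,z)+F(z).
\]
Here $\log\psi(0,z)=-\int_0^Xm\,dx$, and $F$ is holomorphic in $\{b>b_0\}$ and real on $(-\infty,-b_0^2)$.

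Let $z=\lambda+i0$, where $\lambda<-b_0^2$ is not an eigenvalue. Then $ik=-|\lambda|^{1/2}$ and $\im\log\psi(0,z)=-\pi\,\#\{j:\lambda_j<\lambda\}$. Near $\lambda_j$, the function $m(0,z)-\gamma_j/(\lambda_j-z)$ is holomorphic and real on the real axis. The Stieltjes inversion formula gives \eqref{muneg} on $(-\infty,-b_0^2)$, and $b_0$ is arbitrary. \qed

\section{Proof of Lemma \ref{evol}}\label{B}

The identities \eqref{dME} follow by integration by parts from $q_t=-\Theta_x$.

Let $\mathcal L:=-\partial_x^2+q$, with no boundary condition, and let $B\psi:=(2q+4z)\psi_x-q_x\psi$. If $\mathcal L\psi=z\psi$, a direct computation gives the Lax relation
\be\label{lax}
(\mathcal L-z)B\psi=(q_{xxx}-6qq_x)\psi=-q_t\psi.
\ee
Suppose that $z$ is not an eigenvalue, and normalize $\psi(0,z)=1$. By the resolvent formula, $\psi$ is $C^1$ in $t$ with values in every $H^s$. By \eqref{lax}, $\psi_t-B\psi$ is an $L^2$ solution of $(\mathcal L-z)\chi=0$, and hence a multiple of $\psi$. Wherever $\psi\ne0$, this gives
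\be\label{rt}
r_t=\partial_x(2qm+4zr-q_x).
\ee
At $x=0$, together with \eqref{ric}, this is \eqref{dr}.

Suppose now that $\psi$ has no zeros. From \eqref{rt} and \eqref{ric} we get
\[
\partial_t(r^2)=\partial_x\big(q^2+(2q+4z)r^2-2q_xr\big).
\]
Therefore
\be\label{dG0}
\dot\Gamma=2p_1r-(2p+4z)r^2-p^2.
\ee
Substituting $p_1=2pm+4zr-\Xi$ gives the first identity in \eqref{dG}. For the second one, differentiate \eqref{ric} in $t$, integrate in $x$, and use \eqref{rt}.

Let $A:=2p+4z$, so that $Ar-p_1=\Xi-2ikp$. By \eqref{dME}, \eqref{dG} and \eqref{dG0},
\begin{align*}
\frac d{dt}\big(\|q\|^2+4z\Gamma\big)+2p\dot r&=-p_1^2+2p^3+A\dot\Gamma-4ikp\,\Xi\\
&=-(Ar-p_1)^2-4zp^2-4ikp\,\Xi=-\Xi^2.
\end{align*}
This is \eqref{dPhi}.

Next, \eqref{ImG} gives $\dot\cN=\im\dot\Gamma-\frac\zeta y\im\dot r$. We insert \eqref{dG0} and \eqref{dr}. The terms containing $p_1$ cancel. The terms containing $p$ add up to
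\[
-4p\xi\zeta-\frac\zeta y\big(8abp-4p\xi y+4bp\zeta\big)=-4bp\Big(y-\frac{a^2}y\Big).
\]
The remaining terms are $\frac4y\big(\zeta\im(2ik^3r)-a\im(zr^2)\big)$. Here $E=a^2-b^2$, and
\begin{align*}
\im(2ik^3r)&=2(a^3-3ab^2)\xi-2(3a^2b-b^3)\zeta,\\
\im(zr^2)&=2E\xi\zeta+2ab(\xi^2-\zeta^2).
\end{align*}
So these terms equal $-\frac{8b}y\big((a\xi+b\zeta)^2+2E\zeta^2\big)$, which proves \eqref{dN}.

Finally, put $\chi_j:=\partial_t\psi_j-B\psi_j$ with $z=\lambda_j$. The first two relations in \eqref{chi} follow from \eqref{lax} and $\psi_j(0)=0$. By Green's formula,
\[
\dot\lambda_j=\int\psi_j(\mathcal L-\lambda_j)\chi_j=-\psi_j'(0)\chi_j(0),
\]
which is \eqref{dlam}. Since $g_j'''=4(q-\lambda_j)g_j'+2q_xg_j$, we have
\[
2\psi_jB\psi_j=\partial_x\big(2g_j''-6qg_j+12\lambda_jg_j\big).
\]
This gives \eqref{dg}. Integrating \eqref{dg}, with $\int g_j=1$ and $g_j''(0)=2\gamma_j$, gives the last relation in \eqref{chi}. \qed

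\end{document}
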